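\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sV}{\mathsf V}
\newcommand{\sh}{\mathsf h}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Optimal constants in the strong fractional isoperimetric inequality]{Optimal constants in the strong quantitative fractional isoperimetric inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the strong quantitative isoperimetric inequality for the $s$-perimeter in $\R^n$ holds with constant $Cn/s$, where $C$ is universal. This order is optimal in both parameters. When $s/n$ is below a universal threshold, we show that the best constant for the oscillation index is exactly $1/(2(1-2^{-s/n}))$. Both results extend to the classical perimeter.
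\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Background: constants in local and nonlocal stability estimates}
Let $n\ge2$, let $E\subset\R^n$ have finite positive measure, and define $r$ by $|B_r|=|E|$. Fusco, Maggi and Pratelli \cite{FuMP} proved that the Fraenkel asymmetry and the isoperimetric deficit,
\[
\alpha(E):=\min_{y}\frac{|E\Delta B_r(y)|}{|B_r|},\qquad \delta(E):=\frac{P(E)-P(B_r)}{P(B_r)},
\]
satisfy $\alpha^2\le C(n)\delta$. The transport proof in \cite{FiMP} gives $C(n)$ of order $n^7$. Fusco and Julin \cite{FJ} showed that $\delta$ also controls the oscillation of the normal to $\partial E$. Hensel and Laux \cite{HL} recently reproved this by calibration; see also \cite{GMR} on the computability of their local estimate.

For $s\in(0,1)$, the fractional perimeter \cite{CRS} and its deficit are
\[
P_s(E):=\int_E\int_{E^c}\frac{dx\,dz}{|x-z|^{n+s}},\qquad \delta_s(E):=\frac{P_s(E)-P_s(B_r)}{P_s(B_r)}.
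\]
One has $\delta_s\ge0$, with equality only for balls \cite{FS}. Figalli, Fusco, Maggi, Millot and Morini \cite{F2M3} obtained $\alpha^2\le C(n,s_0)\delta_s$ for $s\ge s_0$, with a non-explicit constant. They conjectured that $C(n,s_0)\approx1/s_0$ as $s_0\to0$ \cite[Remark 1.2]{F2M3}.

The strong form is due to Cinti, Merlino and Ruffini \cite{CMR}. Set
\[
\beta_s(E;y)^2:=\frac{P_s(E)}{P_s(B_r)}-\frac{\int_E|x-y|^{-s}\,dx}{\int_{B_r}|x|^{-s}\,dx},\qquad \beta_s(E):=\min_y\beta_s(E;y),
\]
\[
A_s(E):=\min_y\Big\{\frac{|E\Delta B_r(y)|}{|B_r|}+\beta_s(E;y)\Big\}.
\]
Their main theorem is $A_s^2\le C(n,s)\delta_s$, with a constant that stays bounded as $s\to1$. Replacing $P_s$ by $P$ and $s$ by $1$ gives the indices $\beta$ and $A$ of Fusco and Julin. The argument of \cite{CMR} relies on regularity theory, and it does not determine the behaviour of $C(n,s)$ as $n\to\infty$ or $s\to0$.

\subsection{Main results}
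Consider two equal balls whose distance tends to infinity. In the limit,
\begin{equation}\label{two}
\delta_s\to2^{s/n}-1\le \frac sn,\qquad \beta_s^2\to2^{s/n-1},\qquad \alpha\to1 .
\end{equation}
Our first result says that no set is worse than these by more than a universal factor.

\begin{Theorem}\label{T1}
There is a universal constant $C$ such that, for all $n\ge2$, $s\in(0,1)$ and $0<|E|<\infty$,
\[
A_s(E)^2\le C\,\frac ns\,\delta_s(E).
\]
\end{Theorem}

By \eqref{two} the factor $n/s$ is optimal, already for $\alpha^2$ or $\beta_s^2$ alone. In particular the conjecture of \cite{F2M3} holds. The proof uses no compactness, so $C$ could be traced through it; we have not computed a value. For $\beta_s$ we can remove the universal factor when $s/n$ is small.

\begin{Theorem}\label{T2}
There is a universal $\sigma_0>0$ such that, if $n\ge2$, $s\in(0,1)$ and $s/n\le\sigma_0$, then
\begin{equation}\label{best}
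\beta_s(E)^2\le\frac{\delta_s(E)}{2(1-2^{-s/n})}
\end{equation}
whenever $0<|E|<\infty$ and $P_s(E)<\infty$. Equality holds only for balls. The constant cannot be lowered.
\end{Theorem}

This covers every $s$ when $n\ge1/\sigma_0$, and every $n$ when $s\le2\sigma_0$. We conjecture that \eqref{best} holds for all $n$ and $s$, but we do not prove this, and our $\sigma_0$ is not explicit. In the finitely many remaining dimensions, Theorem \ref{T1} gives \eqref{best} up to a universal factor. Two distant equal balls also determine the threshold in the liquid drop model, as Chodosh and Gianocca \cite{CG} proved by different methods.

If $E$ has finite perimeter, then $(1-s)P_s(E)\to\omega_{n-1}P(E)$ as $s\to1$ by \cite{Dav}, where $\omega_k$ is the volume of the unit ball of $\R^k$. The potentials converge uniformly in $y$. This gives the following consequence.

\begin{Corollary}
If $E$ has finite perimeter and $0<|E|<\infty$, then $\alpha(E)^2\le A(E)^2\le Cn\,\delta(E)$. If $n\ge1/\sigma_0$, the best constant in the Fusco--Julin inequality $\beta^2\le C(n)\delta$ is $1/(2(1-2^{-1/n}))$.
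\end{Corollary}

We now describe the proofs. The starting point is the ground state identity of Frank and Seiringer \cite{FS}, which is also a calibration in the sense of Cabr\'e \cite{Cab}. It writes $\beta_s^2$ as the energy of the pairs of points that are in the wrong radial order. We observe that, in the variable $\xi=|x|^{(n-s)/2}$, this energy decreases when the part of $E$ in $\{\xi>M\}$ is moved by $\xi\mapsto\xi-M$. This is a substitute for the truncation $u\mapsto(u-M)_+$ of functions.

With this tool we can follow the scheme of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} for the Sobolev inequality (see \cite{CLT} for other orders). One cuts a perturbation into ranges, uses a spectral gap in the near range and the sharp inequality itself in the far range, and then globalizes along a path of rearrangements, an idea of Christ \cite{Chr}. In the near range we smooth a height function, as \cite{HL} does for $s=1$.

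Theorem \ref{T2} also needs a concentration--compactness alternative, in the spirit of \cite{Lio}, that is uniform in the dimension. We derive it from a bound on the entropy of random marginals of $E$.

Section \ref{S2} fixes notation and introduces the excess, which is estimated in Section \ref{S3}. Theorem \ref{T1} is proved in Section \ref{S4}. Section \ref{S5} establishes the alternative, and Section \ref{S6} proves Theorem \ref{T2}.

\section{Preliminary notions and results}\label{S2}

The letters $c,C$ denote positive universal constants. All sets are Borel, and $B=B_1(0)$. We put
\[
\sigma:=\frac sn,\qquad p:=1-\sigma,\qquad q:=\frac2p\in(2,4),\qquad \gamma:=q-2=q\sigma\in[2\sigma,4\sigma],
\]
and normalize as follows:
\[
m(E):=\frac{|E|}{\omega_n},\quad \sP(E):=\frac{P_s(E)}{P_s(B)},\quad \sV_y(E):=p\int_E\frac{dm(x)}{|x-y|^s},\quad \sV:=\max_y\sV_y .
\]
By rearrangement,
\begin{equation}\label{bath}
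\int_E|x-y|^{-a}\,dm(x)\le\frac n{n-a}\,m(E)^{1-a/n}\qquad(0<a<n).
\end{equation}
With the isoperimetric inequality this gives $\sV\le m^p\le\sP$. Let $\zeta_s:=1-\sV/m^p$, so that $\beta_s^2=\delta_s+\zeta_s$.

We use the coordinates $\xi=|x|^{(n-s)/2}$ and $\theta=x/|x|$. Let $d\theta$ be the uniform probability on the sphere and $d\ell:=d\xi\,d\theta$. Then $|x|^{-s}=\xi^{-\gamma}$, $dm=q\xi^{q-1}d\ell$ and $\sV_0(E)=\int_E2\xi\,d\ell$. For an interval $J\subset(0,\infty)$, the \emph{excess} of $E$ in $J$ is
\[
X(E;J):=\frac2{P_s(B)}\iint_{\{|z|<|x|,\ \xi(x),\xi(z)\in J\}}\frac{\chi_E(x)\chi_{E^c}(z)}{|x-z|^{n+s}}\,dx\,dz ,
\]
and $X(E):=X(E;(0,\infty))$. It is superadditive over disjoint intervals. Write $d:=|\theta-\theta'|$ and $\kappa:=8(n\omega_n)^2/((n-s)^2P_s(B))$. A change of variables gives
\begin{equation}\label{cyl}
X(E;J)=\kappa\iint_{\{\xi'<\xi,\ \xi,\xi'\in J\}}\frac{\chi_E(\xi,\theta)\,\chi_{E^c}(\xi',\theta')}{\big(4\sinh^2\frac{\log(\xi/\xi')}{n-s}+d^2\big)^{(n+s)/2}}\,d\ell\,d\ell' .
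\end{equation}

\begin{Lemma}[cf.\ \cite{FS}]\label{gs}
If $|E|<\infty$, then $\sP(E)=\sV_0(E)+X(E)$.
\end{Lemma}
\begin{proof}
For $a=\chi_E(x)$ and $b=\chi_E(z)$ we have $|a-b|=2a(1-b)+(b-a)$. Integrate against $|x-z|^{-n-s}$ over $\{|x|>t|z|\}$, with $t>1$. By homogeneity, the last term gives $c_t\sV_0(E)$, with $c_t$ independent of $E$. The choice $E=B$ shows that $c_t\to P_s(B)$ as $t\downarrow1$. Monotone convergence concludes the proof.
\end{proof}

Set $Z(F):=\int_F2|\xi^{q-1}-\xi|\,d\ell=p\int_F|1-\xi^{-\gamma}|\,dm$. If $m(E)=1$, then
\begin{equation}\label{XZ}
1-\sV_0(E)=Z(E\Delta B),\qquad \delta_s(E)=X(E)-Z(E\Delta B).
\end{equation}
For any $F$ of finite measure, Lemma \ref{gs} and the isoperimetric inequality give
\begin{equation}\label{iso}
X(F)\ge m(F)^p-\sV_0(F)\ge\sigma\,\sV_0(F)\log\frac1{m(F)}-3\sigma\,\ell(F).
\end{equation}
For the second inequality, note that $m(F)^p\ge\int_F2\xi\,(\xi^q/m(F))^\sigma d\ell$, and use $t^\sigma\ge1+\sigma\log t$ and $\xi\log\xi\ge-1/e$.

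\begin{Lemma}\label{maps}
Let $0<\xi_0<M$.
\begin{itemize}
\item[(\emph{i})] If $F=\{(\xi-M,\theta):(\xi,\theta)\in E,\ \xi>M\}$, then $X(E;(M,\infty))\ge X(F)$.
\item[(\emph{ii})] If $F=\{(\xi_0^2(\frac1\xi-\frac1M),\theta):(\xi,\theta)\notin E,\ \xi_0<\xi<M\}$, then $X(E;(\xi_0,M))\ge X(F)$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\psi$ be the map acting on $\xi$. Every pair counted in $X(F)$ is the image of a pair counted in $X(E;J)$, where $J$ is the interval in question. In (\emph{ii}) this holds because $\psi$ reverses the order and $E$ is replaced by its complement. On $J$ we have $|\psi'|\le1$ and $|\log(\psi(\xi)/\psi(\xi'))|\ge|\log(\xi/\xi')|$. The claim follows from \eqref{cyl}.
\end{proof}

Finally, consider on the sphere the form
\[
\mathcal Q(v):=\frac\kappa4\iint\frac{(v(\theta)-v(\theta'))^2}{d^{\,n+s}}\,d\theta\,d\theta' .
\]
By \cite[Section 2, in particular Proposition 2.3]{F2M3}, it is diagonalized by spherical harmonics, with eigenvalues increasing in the degree. In our normalization, the eigenvalues relative to $L^2(d\theta)$ in degrees $0,1,2$ are $0$, $\gamma$ and $q\gamma$.

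\section{Lower bounds for the excess}\label{S3}

In this section $m(E)=1$ and $P_s(E)<\infty$. We compare $X$ with $Z$ outside, inside and near the unit sphere.

\begin{Lemma}\label{outer}
Let $1\le M\le2$, $O=E\cap\{\xi>M\}$ and $\mu=\int_Oq(\xi-M)^{q-1}d\ell$. Then
\[
X(E;(M,\infty))\ge Z(O)+\sigma\mu\log(1/\mu)-8\sigma\,m(O).
\]
\end{Lemma}
\begin{proof}
Lemma \ref{maps}(\emph{i}) and \eqref{iso} bound the left side below by $\mu^p-\int_O2(\xi-M)\,d\ell$. We have $\mu^p\ge p\mu+\sigma\mu\log(1/\mu)$ and
\[
Z(O)-p\mu+\int_O2(\xi-M)\,d\ell=2\int_O\big(\xi^{q-1}-(\xi-M)^{q-1}-M\big)\,d\ell .
\]
By convexity, the last integrand is at most
\[
M\big((q-1)\xi^\gamma-1\big)\le M\gamma\,\xi^\gamma(1+\log\xi)\le2\gamma\,\xi^{q-1}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{inner}
Let $\frac12\le M\le1$ and $H=\{\xi<M\}\setminus E$. Then
\[
X(E;(0,M))\ge2Z(H)-C\sigma\,m(H).
\]
\end{Lemma}
\begin{proof}
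We claim that every $F\subset B$ with $P_s(F)<\infty$ satisfies
\begin{equation}\label{dir}
R(F):=\frac1{P_s(B)}\iint_{|z|<|x|}\frac{\chi_F(z)\chi_{F^c}(x)}{|x-z|^{n+s}}\,dx\,dz\ge m(F).
\end{equation}
For $r<t$ we have $\int|r\theta-t\theta'|^{-n-s}d\theta=\sum_{j\ge0}c_jr^{2j}t^{-n-s-2j}$. By Pizzetti's formula $c_j>0$, because all iterated Laplacians of $|x|^{-n-s}$ are positive. Let
\[
\lambda_j(t):=\frac{2j}{s+2j}\,t^s\quad(t<1),\qquad \lambda_j(t):=1\quad(t\ge1),
\]
and let $\lambda(r,t)\in[0,1]$ be the mean of the $\lambda_j(t)$ with weights $c_j(r/t)^{2j}$. Then
\[
\chi_F(z)\chi_{F^c}(x)\ge\lambda(|z|,|x|)\,(\chi_F(z)-\chi_F(x)),
\]
with equality if $F=B$. Let $f(r)$ be the mean of $\chi_F$ on $\partial B_r$. Since $\int_r^\infty\lambda_j(t)t^{-1-s-2j}dt=r^{-2j}/(s+2j)$ for $r<1$, we get
\[
\iint_{r<t}\lambda_j(t)(f(r)-f(t))\frac{r^{n-1+2j}}{t^{1+s+2j}}\,dr\,dt=\frac{m(F)}{(s+2j)(n+2j)} .
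\]
Multiply by $c_j$ and sum, which is allowed because $P_s(F)<\infty$. This bounds $R(F)$ below by a constant times $m(F)$, with equality for $B$. As $R(B)=1$, \eqref{dir} follows.

Now $R=\sP-X/2=\sV_0+X/2$, so $X(F)\ge2(m(F)-\sV_0(F))$. Rescale and apply this to $E\cap\{\xi<M\}$, whose excess is $X(E;(0,M))$. We obtain
\[
X(E;(0,M))\ge2\big(\sV_0(H)-M^{-\gamma}m(H)\big).
\]
It remains to note that $Z(H)=\sV_0(H)-p\,m(H)$ and $M^{-\gamma}-p\le C\sigma$.
\end{proof}

For $0<\eta\le1/10$ let $I:=[1-\eta,1+\eta]$, and set
\[
w(\theta):=\int_I(\chi_E-\chi_B)(\xi,\theta)\,d\xi,\qquad \bar w:=\int w\,d\theta,\qquad a:=\int_{(E\Delta B)\cap\{\xi\in I\}}|\xi-1|\,d\ell .
\]

\begin{Lemma}\label{gap}
If $\eta$ is smaller than a universal constant and $\int w(\theta)\theta\,d\theta=0$, then
\[
X(E;I)\ge3\gamma a-\tfrac32\gamma\bar w^2 .
\]
\end{Lemma}
\begin{proof}
Write $X=X(E;I)$. For $\xi\in\R$, let $f(\xi,\theta)$ equal $\chi_E$ on $I$, $1$ below $I$, and $0$ above $I$. For $h>0$ put
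\[
u(h;\theta,\theta'):=\int_\R\big(f(\xi+h,\theta)-f(\xi,\theta')\big)_+\,d\xi\ \ge\ (w(\theta)-w(\theta')-h)_+ .
\]
This vanishes for $h>2\eta$. If $\xi'$ and $\xi=\xi'+h$ lie in $I$, then $2\sinh\frac{\log(\xi/\xi')}{n-s}\le5h/n$. For $h\le\sqrt n\,d/20$, the kernel in \eqref{cyl} is therefore at least $e^{-1/16}d^{-n-s}$. Hence
\begin{equation}\label{Xu}
X\ge0.9\,\kappa\iint d^{-n-s}\int_0^{\sqrt n\,d/20}u(h;\theta,\theta')\,dh\,d\theta\,d\theta' .
\end{equation}

\emph{Step 1: the smoothed height.} Let $T_t=e^{t\Delta}$ be the heat semigroup of the sphere. Take $t=\eta/n$ and $v=T_tw$. The reverse Poincar\'e inequality in nonnegative curvature \cite[Section 4.7]{BGL} gives $|\nabla v|\le\|w\|_\infty/\sqrt{2t}\le\sqrt{\eta n/2}$. So $|v(\theta)-v(\theta')|\le\sqrt n\,d/20$ for small $\eta$.

Replace $u$ in \eqref{Xu} by $(w(\theta)-w(\theta')-h)_+$. The result is a convex, rotation invariant functional of $w$. Since $T_t$ is an average of rotations, this functional does not increase when $w$ is replaced by $v$, and at $v$ it equals $0.9\,\mathcal Q(v)$. As $v$ has no component of degree one,
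\begin{equation}\label{low}
X\ge1.8\,\gamma\,(\|v\|_2^2-\bar w^2).
\end{equation}

\emph{Step 2: small angles.} Let $u(h,\phi)$ be the mean of $u(h;\theta,\theta\cos\phi+\theta^\perp\sin\phi)$ over orthonormal pairs $(\theta,\theta^\perp)$, and let $U(\phi):=\int_0^\infty u(h,\phi)\,dh$. Both are even in $\phi$. The triangle inequality gives $u(h+h',\phi+\phi')\le u(h,\phi)+u(h',\phi')$. Consequently, for integers $k\ge1$,
\begin{equation}\label{sub}
U(k\phi)\le k^2\int_0^{2\eta/k}u(h,\phi)\,dh\le k^2U(\phi),\qquad U(\phi+\phi')\le2U(\phi)+2U(\phi').
\end{equation}
Summing $\mathcal Q$ over the coordinate functions gives $\kappa\iint d^{2-n-s}=4\gamma$. The law of the angle $\phi$ under the probability $\frac{\kappa}{4\gamma}d^{2-n-s}d\theta\,d\theta'$ has a density $\varrho$ on $(0,\pi)$ proportional to $\sin^{-s}(\phi/2)\cos^{n-2}(\phi/2)$, which is decreasing. By \eqref{Xu},
\[
X\ge3\gamma\int_0^\pi\phi^{-2}\int_0^{\phi/40}u(h,\phi)\,dh\ \varrho(\phi)\,d\phi .
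\]
Let $\phi_0=\sqrt\eta\le1/160$. On the interval $2^{-j}[\phi_0/2,\phi_0]$ we have $2\eta/2^j\le\phi/40$. There, \eqref{sub} with $k=2^j$ bounds the integrand below by $\phi_0^{-2}U(2^j\phi)\varrho(2^{-j}\phi_0)$. Moreover,
\[
\sum_{j\ge0}2^{-j}\phi_0\,\varrho(2^{-j}\phi_0)\ge\int_0^{2\phi_0}\varrho\ge\frac{2\phi_0}\pi .
\]
It follows that $\int_{\phi_0/2}^{\phi_0}U\le\phi_0^2X/\gamma$. For $0\le\phi\le\phi_0/4$, average $U(\phi)\le2U(\phi')+2U(\phi'+\phi)$ over $\phi'\in[\phi_0/2,3\phi_0/4]$ to get $U(\phi)\le16\phi_0X/\gamma$. By \eqref{sub} again,
\begin{equation}\label{high}
U(\phi)\le16\,(1+4\phi/\phi_0)^2\,\phi_0X/\gamma\qquad(0\le\phi\le\pi).
\end{equation}

\emph{Step 3: conclusion.} Let $\bar f(\xi,\cdot)=T_tf(\xi,\cdot)$ and $b=\bar f-\chi_{\{\xi<1\}}$. Then $\int b\,d\xi=v$ and $\int(\xi-1)b\,d\ell=a$. For each $\theta$, expanding the product gives
\[
\iint_{\xi'<\xi}\bar f(\xi,\theta)(1-\bar f(\xi',\theta))\,d\xi\,d\xi'=\int(\xi-1)b\,d\xi-\tfrac12v(\theta)^2 .
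\]
The integral of the left side in $\theta$ is the mean $\bar U$ of $U(\phi)$, with $\phi$ distributed according to the kernel of $T_{2t}$. Under this law, the mean of $1-\cos\phi$ is $1-e^{-2t(n-1)}\le2\eta$, so the mean of $\phi^2$ is at most $\pi^2\phi_0^2$. By \eqref{low} and \eqref{high},
\[
2a=\|v\|_2^2+2\bar U\le\bar w^2+\Big(\frac1{1.8}+C\sqrt\eta\Big)\frac X\gamma\le\bar w^2+\frac{2X}{3\gamma}
\]
for small $\eta$.
\end{proof}

\section{Stability near the ball and proof of Theorem \ref{T1}}\label{S4}

Fix a universal $\eta$ for which Lemma \ref{gap} holds and $2|\xi^{q-1}-\xi|\le\frac52\gamma|\xi-1|$ on $I$. Define $\Psi(\xi):=\int_1^\xi\chi_I(t)\,t^{2/(n-s)-q}dt$ and, for $m(E)=1$,
\[
D(E):=\min_y\int_{(E-y)\Delta B}|\Psi|\,dm=\min_y\int_{E-y}\Psi\,dm-\int_B\Psi\,dm .
\]
The function of $y$ is $C^1$ and tends to its supremum at infinity, so the minimum is attained. We say that $E$ is \emph{centered} if it is attained at $y=0$. Since $\nabla_x\Psi\,dm=n\chi_I\theta\,d\ell$, a centered set satisfies $\int w\theta\,d\theta=0$. The functional $D$ is continuous in $L^1$ and vanishes exactly on balls.

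\begin{Proposition}\label{local}
There is a universal $D_0\in(0,1/2)$ with the following property. If $E$ is centered, $m(E)=1$ and $0<D:=D(E)\le D_0$, then
\[
m(E\Delta B)^2\le CD\le \frac{C\,\delta_s(E)}\sigma,\qquad 1-\sV_0(E)\le C\,\delta_s(E)\Big(1+\frac1{\sigma\log(1/D)}\Big).
\]
\end{Proposition}
\begin{proof}
We may assume that $\delta:=\delta_s(E)$ is finite. Let
\[
H=\{\xi<1-\eta\}\setminus E,\qquad O=E\cap\{\xi>1+\eta\},\qquad b=m(H)+m(O).
\]
Then $cD\le a+b\le CD$, and the volume constraint gives $|\bar w|\le C(a+b)$. A subset of $I$ of length $l$ has $\int|\xi-1|\,d\xi\ge l^2/4$, so $m(E\Delta B)^2\le C(a+b)\le CD$. By the choice of $\eta$,
\begin{equation}\label{Zs}
Z(E\Delta B)\le Z(H)+Z(O)+\tfrac52\gamma a .
\end{equation}

Add the estimates of Lemmas \ref{outer}, \ref{inner} and \ref{gap} on the three intervals determined by $I$. By \eqref{XZ} and \eqref{Zs},
\[
\delta\ge\sigma a+Z(H)-C_1\sigma b-C\sigma D^2
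\]
for a universal $C_1\ge1$. Put $\xi_0=e^{-C_1-1}$. On $\{\xi<\xi_0\}$ we have $p(\xi^{-\gamma}-1)\ge2(C_1+1)\sigma$, so that $\frac12Z(H)\ge(C_1+1)\sigma\,m(H\cap\{\xi<\xi_0\})$. With $b':=m(O)+m(H\cap\{\xi>\xi_0\})$ and $D_0$ small, we obtain
\begin{equation}\label{eA}
\delta\ge c\,\sigma D+\tfrac12Z(H)-C\sigma b' .
\end{equation}

To absorb $b'$ we cut at different levels. Apply Lemma \ref{outer} with $M=1+\eta/2$. The set $E\cap\{\xi>M\}$ contains $O$ and has mass at most $CD$, and $c\,m(O)\le\mu\le CD$. Next apply Lemma \ref{maps}(\emph{ii}) with $M=1-\eta/2$, followed by \eqref{iso}. The set $F$ there satisfies $m(F)+\ell(F)\le CD$ and $\sV_0(F)\ge c\,m(H\cap\{\xi>\xi_0\})$. Adding the two bounds,
\[
X(E)\ge Z(O)+c\,\sigma b'\log(1/D)-C\sigma D .
\]
By \eqref{XZ} and \eqref{Zs},
\begin{equation}\label{eB}
\delta\ge c\,\sigma b'\log(1/D)-Z(H)-C\sigma D .
\end{equation}
Add a small universal multiple of \eqref{eB} to \eqref{eA}, and then decrease $D_0$. This yields
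\[
\sigma D+Z(H)+\sigma\,m(O)\log(1/D)\le C\delta .
\]
Since $Z(O)\le m(O)$, the bound on $1-\sV_0(E)=Z(E\Delta B)$ follows from \eqref{Zs}.
\end{proof}

\begin{Lemma}\label{path}
There is a universal $K_0>0$ such that $D(E)\le D_0$ whenever $m(E)=1$ and $\delta_s(E)\le K_0\sigma$.
\end{Lemma}
\begin{proof}
Polarization with respect to a half-space preserves the volume and does not increase $P_s$. Finitely many polarizations bring $E$ arbitrarily close to a ball in $L^1$ \cite{VS}. The polarization of a set $F$ towards $\{x\cdot e<t\}$ depends continuously on $t$ in $L^1$, and tends to $F$ as $t\to+\infty$. So $E$ is joined to a set with $D<D_0$ by an $L^1$-continuous path along which $\delta_s\le\delta_s(E)$. If $D(E)>D_0$, some $E'$ on this path has $D(E')=D_0$. Proposition \ref{local} then gives $\delta_s(E)\ge\delta_s(E')\ge c\,\sigma D_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
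We may assume that $m(E)=1$, that $E$ is centered, and that it is not a ball. Taking $y=0$ in the definition of $A_s$,
\[
A_s(E)^2\le2\,m(E\Delta B)^2+2\delta_s(E)+2(1-\sV_0(E)).
\]
If $\delta_s(E)\le K_0\sigma$, we conclude by Lemma \ref{path} and Proposition \ref{local}. Otherwise the right side is at most $10+2\delta_s(E)\le C\delta_s(E)/\sigma$.
\end{proof}

Since $\beta_s^2=\delta_s+\zeta_s$, inequality \eqref{best} is equivalent to
\[
\eps\,\zeta_s(E)\le\delta_s(E),\qquad\text{where}\quad\eps:=\frac{2-2^p}{2^p-1}.
\]
Note that $\eps\le C\sigma$, and $\eps/\sigma\to2\log2$ as $\sigma\to0$. Lemma \ref{path} and Proposition \ref{local} thus give the following.

\begin{Corollary}\label{near}
There is a universal $K_1>0$ such that $\eps\,\zeta_s(E)\le\frac12\delta_s(E)$ whenever $\sigma\le K_1$ and $\delta_s(E)\le K_1\sigma$.
\end{Corollary}

\section{Concentration or splitting, uniformly in the dimension}\label{S5}

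The goal of this section is the following alternative. Here and below, $n$, $s$ and $E$ vary along a sequence whose index we omit.

\begin{Proposition}\label{alt}
Suppose that $\sigma\to0$, $m(E)=1$ and $\delta_s(E)\le K\sigma$, with $K$ fixed. Along a subsequence, either $\sV(E)\to1$, or there are partitions $E=E'\cup E''$ with
\[
m(E')\to t\in(0,1),\qquad \sP(E')+\sP(E'')\le\sP(E)+o(\sigma).
\]
\end{Proposition}

We first estimate the cost of cutting along a hyperplane.

\begin{Lemma}\label{cut}
Let $m(E)=1$, $|e|=1$, $r>0$, and let $J\subset\R$ satisfy $0<|J|<\infty$. Put $S=\{x\in E:\operatorname{dist}(x\cdot e,J)<r\}$. For some $t\in J$, the sets $E'=E\cap\{x\cdot e<t\}$ and $E''=E\setminus E'$ satisfy
\[
\sP(E')+\sP(E'')\le\sP(E)+\frac{C\sigma}{|J|}\big(\sqrt{m(S)}+\vartheta\big).
\]
Here $\vartheta\le1/r$ if $r\ge2$. If $r$ is fixed, then $\vartheta\to0$ as $n\to\infty$, uniformly in $s$.
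\end{Lemma}
\begin{proof}
The cost of the cut is $2P_s(B)^{-1}\int_{E'}\int_{E''}|x-z|^{-n-s}$. If $x$ and $z$ are separated by a cut at some $t\in J$, then $x\in S$ or $|x-z|\ge r$. So the integral of the cost over $J$ is at most $2(I_1+I_2)/P_s(B)$, where
\[
I_1=\int_S\int_E\frac{|(x-z)\cdot e|}{|x-z|^{n+s}},\qquad I_2=\int_E\int_E\max\{|x-z|,r\}^{1-n-s}.
\]
The function $g(t)=m(B\cap(B+te))$ is log-concave, with $g(0)=1$ and $-g'(0^+)=\omega_{n-1}/\omega_n\ge c\sqrt n$. Hence $-g'\ge c\sqrt n\,g$ and $\sqrt{g(t)}\le g(t/2)$. In particular,
\[
P_s(B)=\frac{n\omega_n^2}s\int_0^2(-g'(t))\,t^{-s}dt\ge\frac{n\omega_n^2}s\max\Big\{\frac12,\ c\sqrt n\int_0^2g(t)\,t^{-s}dt\Big\}.
\]
Since $n/(n+s-1)\le2$, the symmetric decreasing rearrangement of $|x\cdot e||x|^{-n-s}$ is at most $n^{-1/2}|x|^{1-n-s}$. Riesz's rearrangement inequality gives
\[
I_1\le\frac{n\omega_n^2}{\sqrt n}\int_0^2\min\{m(S),g(t)\}\,t^{-s}dt\le\frac{2n\omega_n^2\sqrt{m(S)}}{\sqrt n}\int_0^2g(t)\,t^{-s}dt,
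\]
so $I_1\le C\sigma\sqrt{m(S)}\,P_s(B)$. In the same way $I_2\le2\sigma\vartheta P_s(B)$, with
\[
\vartheta:=n\int_0^2g(t)\,t^{n-1}\max\{t,r\}^{1-n-s}\,dt .
\]
For $r\ge2$ this equals $r^{1-n-s}$. For $r<2$, split the integral at $r/2$ and use $g(t)\le e^{-nt^2/8}$ to get $\vartheta\le2^{1-n}+4nr^{-1}e^{-nr^2/32}$.
\end{proof}

From now on, $\bx$ is a uniformly distributed random point of $E$. In integrals with respect to $x'$ we write $u=x-x'$.

\begin{Lemma}\label{ent}
Let $m(E)=1$ and $\delta_s(E)\le K\sigma$.
\begin{itemize}
\item[(\emph{i})] For $n$ large and every unit vector $e$, we have $\Ex\log N_e(\bx)\ge-K-C$, where
\[
N_e(x):=\int_E\frac1{|u|}\exp\Big(-\frac{n(e\cdot u)^2}{2|u|^2}\Big)\,dm(x').
\]
\item[(\emph{ii})] Fix an integer $k\ge1$ and $\lambda\in(0,1)$. As $n\to\infty$, we have $\Ex\log N(\bx)\ge-K-\frac{(1-\lambda)k}2-o(1)$, where
\[
N(x):=\int_E\Big((1-\lambda)|u|^2+\lambda\Big(u\cdot\frac x{|x|}\Big)^2\Big)^{-k/2}dm(x').
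\]
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\sh$ denote differential entropy and $\Pi_L$ the orthogonal projection on a $k$-dimensional subspace $L$.

\emph{Step 1: upper bounds on the entropy.} Recall that $P_s(E)$ is a constant times $\int|v|^s|\hat\chi_E(v)|^2dv$. Define
\[
\sP_L(E):=\frac{\int|\Pi_{L^\perp}v|^s|\hat\chi_E|^2\,dv}{\int|\Pi_{L^\perp}v|^s|\hat\chi_B|^2\,dv}.
\]
By Plancherel's theorem, the numerator is a constant times the integral of the $s$-perimeters of the slices of $E$ parallel to $L^\perp$. Let $\rho$ be the density of $\sqrt n\,\Pi_L\bx$, let $\rho_B$ be the same density for $B$, and put $\sigma'=s/(n-k)$. The isoperimetric inequality on the slices, which is an equality for $B$, and Jensen's inequality give
\[
\sP_L(E)\int\rho_B^{1-\sigma'}\ge\int\rho^{1-\sigma'}\ge e^{\sigma'\sh(\rho)} .
\]
Here $\rho_B(z)=b_n(1-|z|^2/n)_+^{(n-k)/2}$ with $b_n\to(2\pi)^{-k/2}$. Under $\rho_B$ the mean of $(1-|z|^2/n)^{-1}$ is $n/(n-k)$, so $\int\rho_B^{1-\sigma'}\le b_n^{-\sigma'}(n/(n-k))^{s/2}$. Therefore
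\begin{equation}\label{hL}
\sh(\sqrt n\,\Pi_L\bx)\le\frac k2\log(2\pi e)+o(1)+\frac1{\sigma'}\log\sP_L(E).
\end{equation}
The mean of $\sP_L(E)$ over all $L$ is $\sP(E)$, so the mean of the last term is at most $K$. If $k=1$, then for every $L$
\[
\sP_L(E)\le\frac{\sP(E)}{\int(1-\theta_1^2)^{s/2}d\theta}\le\Big(\frac{n-2}{n-3}\Big)^{s/2}\sP(E),
\]
and the last term in \eqref{hL} is at most $K+C$.

For a $k\times n$ matrix $\Gamma$ with row space $L$, we have $\sh(\Gamma\bx)=\sh(\sqrt n\,\Pi_L\bx)+\frac12\log\det(\Gamma\Gamma^T/n)$. Let $G$ be a standard Gaussian $k\times n$ matrix independent of $\bx$; entropies are computed for fixed $G$. By concavity of $\log\det$,
\begin{equation}\label{hG}
\Ex\,\sh(G\bx)\le\frac k2\log(2\pi e)+K+o(1),
\end{equation}
and, for $k=1$,
\begin{equation}\label{hGe}
\Ex\,\sh((G+\sqrt n\,e)\cdot\bx)\le K+C .
\end{equation}

\emph{Step 2: lower bounds on the entropy.} Let $\Gamma$ be either of these random matrices, and let $\rho_\Gamma$ be the density of $\Gamma\bx$. Let $\pi_u$ be the density at $0$ of the Gaussian vector $\Gamma u$. For continuous $F>0$, the coarea formula gives
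\[
\Ex_\Gamma[\rho_\Gamma(\Gamma x)F(\Gamma)]=\int_E\pi_u\,\Ex[F(\Gamma)\mid\Gamma u=0]\,dm(x').
\]
We allow $F=F_x$ to depend on $x$. Jensen's inequality in $\Gamma$ gives
\[
\Ex\,\sh(\Gamma\bx)=-\Ex\log\rho_\Gamma(\Gamma\bx)\ge\Ex\log F_\bx(\Gamma)-\Ex_\bx\log\Ex_\Gamma[\rho_\Gamma(\Gamma\bx)F_\bx(\Gamma)] .
\]
For $\Gamma=G+\sqrt n\,e$ and $F=1$, the inner expectation is $N_e(\bx)/\sqrt{2\pi}$, and (\emph{i}) follows from \eqref{hGe}.

For $\Gamma=G$, take $F_x=\exp(\lambda|G\nu|^2/2)$ with $\nu=x/|x|$. Then $\Ex\log F_x=\lambda k/2$, $\pi_u=(2\pi)^{-k/2}|u|^{-k}$, and
\[
\Ex[F_x\mid Gu=0]=\big(1-\lambda+\lambda(\nu\cdot u)^2/|u|^2\big)^{-k/2}.
\]
The inner expectation is now $(2\pi)^{-k/2}N(\bx)$, and (\emph{ii}) follows from \eqref{hG}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alt}]
We repeatedly use
\begin{equation}\label{Vlow}
\sV(E)\ge pR^{-s}\,\Pb(|\bx-y|\le R).
\end{equation}

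\emph{Step 1: bounded dimension.} Suppose that $n$ is constant along a subsequence, so that $s\to0$. Translate $E$ so that every coordinate of $\bx$ has median $0$. If the laws of $\bx$ are tight, then $\sV(E)\to1$ by \eqref{Vlow}. Otherwise, along a subsequence, there are a signed coordinate vector $e$ and $R\to\infty$ such that $\Pb(e\cdot\bx>R)$ is bounded away from $0$. Lemma \ref{cut} with $J=(0,R)$ and $r=2$ gives the partition.

From now on $n\to\infty$.

\emph{Step 2: structure of the marginals.} Fix $\tau,\epsilon\in(0,1)$ and a unit vector $e$. Call $x\in E$ \emph{good} if $N_e(x)\ge\tau$. By \eqref{bath} we have $N_e\le2$, so Lemma \ref{ent}(\emph{i}) gives
\begin{equation}\label{bad}
\Pb(\bx\text{ is not good})\le\frac{K+C}{\log(2/\tau)} .
\end{equation}
The region $|u|>4/\tau$ contributes at most $\tau/4$ to $N_e(x)$. For $n$ large in terms of $\tau$ and $\epsilon$, so does the region where $|u|\le4/\tau$ and $|e\cdot u|>\epsilon$. By \eqref{bath}, every good $x$ therefore satisfies
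\begin{equation}\label{good}
m\big(\{x'\in E:|x-x'|\le4/\tau,\ |e\cdot(x-x')|\le\epsilon\}\big)\ge\tau^2/16 .
\end{equation}
Taking a maximal separated subset, we see that the values $e\cdot x$ at good points are covered by at most $16/\tau^2$ intervals of radius $2\epsilon$.

\emph{Step 3: splitting.} Let $\mu_e$ be a median of $e\cdot\bx$. Suppose that, for some $\epsilon_0>0$, the quantity $\sup_e\Pb(|e\cdot\bx-\mu_e|>\epsilon_0)$ does not tend to $0$. Along a subsequence, there are then directions $e$ and intervals $J_0$ of length $\epsilon_0$ such that the mass of $e\cdot\bx$ on each side of $J_0$ is bounded away from $0$.

Given $\tau$, choose $\epsilon\le\epsilon_0\tau^2/200$. Enlarge the intervals of Step 2 to radius $3\epsilon$ and remove them from $J_0$. The remaining set $J$ has $|J|\ge\epsilon_0/2$. Apply Lemma \ref{cut} with $r=\epsilon$. The set $S$ contains no good point, so by \eqref{bad} the cut costs at most
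\[
\frac{C\sigma}{\epsilon_0}\Big(\sqrt{\frac{K+C}{\log(2/\tau)}}+o(1)\Big).
\]
Letting $\tau\to0$ slowly along the sequence gives the partition.

\emph{Step 4: concentration.} In the remaining case, $\sup_e\Pb(|e\cdot\bx-\mu_e|>\epsilon)\to0$ for every $\epsilon>0$. By \eqref{bad} and \eqref{good} with a fixed small $\tau$, a ball of fixed radius contains a part of $E$ whose mass is bounded away from $0$. Place the origin at the barycenter of that part. Then $\sup_e|\mu_e|\to0$, and hence
\begin{equation}\label{pin}
\sup_e\Pb(|e\cdot\bx|>\epsilon)\to0\qquad\text{for every }\epsilon>0 .
\end{equation}
Fix $k$, $\lambda$, $R>1$ and $\epsilon<1/2$. The integrand of $N(x)$ is bounded by both $\big||x|-x'\cdot x/|x|\big|^{-k}$ and $(1-\lambda)^{-k/2}|u|^{-k}$. Use the first bound where $|x'\cdot x|\le\epsilon|x|$ and the second elsewhere. By \eqref{pin} and \eqref{bath},
\[
N(x)\le(|x|-\epsilon)^{-k}+o(1)\quad\text{uniformly in }|x|\ge1-\epsilon .
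\]
Moreover $N\le2(1-\lambda)^{-k/2}$ everywhere for large $n$, and $\Pb(|\bx|<1-\epsilon)\le(1-\epsilon)^n\to0$. With $\pi_R:=\limsup\Pb(|\bx|>R)$, Lemma \ref{ent}(\emph{ii}) gives
\[
k\big[\pi_R\log(R-\epsilon)+(1-\pi_R)\log(1-2\epsilon)\big]\le K+\tfrac12(1-\lambda)k .
\]
Let $\epsilon\to0$ and $\lambda\to1$, and then $k\to\infty$. We find $\pi_R=0$ for every $R>1$, so $\sV(E)\to1$ by \eqref{Vlow}.
\end{proof}

\section{Minimality of the ball and proof of Theorem \ref{T2}}\label{S6}

As in \cite{CMR}, we view the inequality as a minimization problem. Set
\[
\mathcal G(E):=\sP(E)+\eps\sV(E)-(1+\eps)\,m(E)^p=m(E)^p\big(\delta_s(E)-\eps\zeta_s(E)\big),
\]
and $\Theta:=\inf\{\mathcal G(E):m(E)=1\}\in[-\eps,0]$. The function
\[
\Lambda(t):=(1+\eps)t^p+(1-t)^p-1-\eps
\]
is concave and vanishes at $1/2$ and $1$, so it is nonnegative on $[1/2,1]$. As $\sigma\to0$, locally uniformly in $(0,1)$,
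\[
\Lambda(t)/\sigma\to\Lambda_0(t):=-t\log t-(1-t)\log(1-t)-2(1-t)\log2 .
\]
The limit vanishes at $1/2$ and is positive on $(1/2,1)$.

\begin{proof}[Proof of Theorem \ref{T2}]
The constant cannot be lowered, by \eqref{two}. Suppose that the rest of the statement fails. Then along a sequence with $\sigma\to0$ there are sets $E$, not balls, with $m(E)=1$ and $\mathcal G(E)\le0$. Replacing $E$ by a near minimizer when $\Theta<0$, we may also assume $\mathcal G(E)\le\Theta+\sigma^2$.

\emph{Step 1: $E$ is close to two equal balls.} We have $0<\delta_s(E)\le\eps\zeta_s(E)\le C\sigma$. Corollary \ref{near} forces $\delta_s(E)>K_1\sigma$, so $\zeta_s(E)\ge c$. Proposition \ref{alt} therefore provides a partition $E=E'\cup E''$, and we may assume $m(E')\to t\in[1/2,1)$. Since $\sV(E)\ge\sV(E')$,
\[
\Theta+\sigma^2\ge\mathcal G(E)\ge m(E')^p\,\Theta+\Lambda(m(E'))+m(E'')^p\,\delta_s(E'')-o(\sigma).
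\]
As $\Theta\le0$, it follows that $\Lambda_0(t)\le0$. Thus $t=1/2$ and $\delta_s(E'')=o(\sigma)$. Exchanging the two pieces, we also get $\delta_s(E')=o(\sigma)$. Hence
\begin{equation}\label{log2}
\delta_s(E)=(\log2+o(1))\,\sigma .
\end{equation}
By Theorem \ref{T1}, there are points $y',y''$ with
\[
m(E'\setminus B_1(y'))+m(E''\setminus B_1(y''))\to0 .
\]
Let $d=|y'-y''|$. From \eqref{log2} and $\delta_s(E)\le\eps\zeta_s(E)$ we obtain
\[
\tfrac12+o(1)\ge\sV(E)\ge\sV_{y'}(E)\ge\tfrac12+\tfrac12(d+1)^{-s}-o(1).
\]
Therefore $d\to\infty$.

\emph{Step 2: repulsion outweighs the cost of a cut.} Apply Lemma \ref{cut} with $e=(y''-y')/d$, $J=y'\cdot e+[d/3,2d/3]$ and $r=d/6$. Both $m(S)$ and $\vartheta$ tend to $0$. We get a partition $E=F'\cup F''$ with
\[
\sP(F')+\sP(F'')\le\sP(E)+o(\sigma/d),\qquad m(F'\Delta E')\to0 .
\]
By symmetry we may assume $m(F')\ge1/2$. Since $m(F')^p+m(F'')^p=1+(\log2+o(1))\sigma$, \eqref{log2} gives $\delta_s(F')=o(\sigma)$. By Corollary \ref{near}, $\mathcal G(F')\ge0$ and $\sV(F')\to1/2$.

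Choose $z$ with $\sV_z(F')=\sV(F')$. If $|z-y'|\ge d$, then \eqref{bath} would give $\sV_z(F')\le(d-1)^{-s}+o(1)$, which tends to $0$ by Step 1. So $|z-y'|<d$ eventually, and
\[
\sV(E)\ge\sV(F')+\sV_z(F'')\ge\sV(F')+c\,(2d+1)^{-s}\ge\sV(F')+c/d .
\]
Using $\sP(F'')\ge m(F'')^p$, we conclude that
\[
\mathcal G(E)\ge\mathcal G(F')+\Lambda(m(F'))+\frac{c\,\eps}d-o\Big(\frac\sigma d\Big)>0
\]
far along the sequence. This contradicts $\mathcal G(E)\le0$.
\end{proof}

\end{document}
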